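\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\ff}{\mathbf{f}}
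\newcommand{\xx}{\mathbf{x}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}
\title[The Cauchy problem in bimetric gravity]{Local well-posedness and nonlinear stability of de Sitter space in ghost-free bimetric gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vacuum equations of Hassan--Rosen bimetric gravity under the strict Higuchi bound. Near any solution of general relativity, we reduce them to a strongly hyperbolic first-order system and prove local well-posedness in $H^r$, $r>5/2$. We then show that de Sitter space is globally nonlinearly stable. All the ghost-free interaction terms are allowed, and no symmetry is assumed.

\bigskip
\noindent\textbf{Keywords:} bimetric gravity; strong hyperbolicity; local well-posedness; de Sitter space; cosmic no-hair.

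\bigskip
\noindent\textbf{Mathematics Subject Classification (2020):} Primary: 35Q75; Secondary: 35L60, 83C05, 83D05.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bimetric gravity describes two interacting Lorentzian metrics, or equivalently a massless graviton coupled to a massive one. Hassan and Rosen \cite{HR} obtained a version free of the Boulware--Deser ghost \cite{BD} by giving dynamics to the reference metric in the massive gravity of de Rham, Gabadadze and Tolley \cite{dRGT}. Their theory is now a standard alternative to general relativity in cosmology and black hole physics (see the review \cite{SvS}). Our subject is its Cauchy problem, both for short times and in the large.

The unknowns are two metrics $g$ and $\tilde g$ on a four-manifold, with Einstein tensors $G$ and $\tilde G$. Let $E=\sqrt{g^{-1}\tilde g}$ be the principal square root, let $s_n(E)$ be the elementary symmetric functions of its eigenvalues, and put $Y_n(E)=\sum_{i=0}^n(-1)^is_{n-i}(E)E^i$. In vacuum, the field equations are
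\begin{equation}\label{E:HR}
g^{-1}G+\sum_{n=0}^3\beta_nY_n(E)=0,\qquad
\tilde g^{-1}\tilde G+\kappa\sum_{n=0}^3\beta_{4-n}Y_n(E^{-1})=0 .
\end{equation}
Here $\beta_0,\dots,\beta_4$ are real constants and $\kappa>0$ is the ratio of the two gravitational constants. We suppose that
\begin{equation}\label{E:Lambda}
\Lambda:=\beta_0+3\beta_1+3\beta_2+\beta_3=\kappa(\beta_1+3\beta_2+3\beta_3+\beta_4),
\end{equation}
so that each solution of $\Ric(g)=\Lambda g$ gives a solution $\tilde g=g$ of \eqref{E:HR}. Solutions in which $\tilde g$ is a constant positive multiple of $g$ reduce to this case after a rescaling. The mass $m$ of the massive graviton is defined by
\[
\mu=\beta_1+2\beta_2+\beta_3,\qquad m^2=(1+\kappa)\mu .
\]
Our standing assumption is the strict form of Higuchi's bound \cite{Hig},
\begin{equation}\label{E:Higuchi}
m^2>\max\{0,\,2\Lambda/3\}.
\end{equation}

We work on the product of a time interval with a closed oriented three-manifold $\Sigma$, which is always parallelizable. The indices $a,b,c$ run from $0$ to $3$, the indices $I,J,L$ run from $1$ to $3$, and the signature is $(-+++)$. Let $f^a$ be an orthonormal coframe for $\tilde g$. When $g$ is near $\tilde g$, there is a unique orthonormal coframe $e^a$ for $g$ that is near $f^a$ and satisfies $e_a\wedge f^a=0$. Denote the connection forms of $e$ and $f$ by $\omega,\tilde\omega$ and their curvature forms by $R,\tilde R$, and set
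\[
\Theta=(e,f,\omega,\tilde\omega,R,\tilde R).
\]
We use Gaussian coordinates for $\tilde g$ and a parallel frame:
\begin{equation}\label{E:gauge}
f^0=dt,\qquad f^I(\partial_t)=0,\qquad \tilde\omega(\partial_t)=0 .
\end{equation}
Any smooth solution can be put in this gauge near a $\tilde g$-spacelike hypersurface. Norms refer to the components of $f^I$ in a fixed coframe of $\Sigma$, and to the components of all other forms in the coframe $f^a$. The norm of $H^r(\Sigma)$ is written $\|\cdot\|_r$. An \emph{initial data set} is a value of $\Theta$ along $\{t=0\}$ that satisfies the constraints of Definition \ref{D:data}. These constraints hold for every solution.

Our two main results follow. Their hypotheses and their relation to earlier work are discussed afterwards.

\begin{theorem}\label{T:local}
Assume \eqref{E:Lambda} and \eqref{E:Higuchi}, and let $r>5/2$. For every $\rho>0$ there is a $\delta>0$ with the following property. Suppose that an initial data set of class $H^r$ satisfies, pointwise on $\Sigma$,
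\[
|R|\le\rho,\qquad |e-f|+|\omega-\tilde\omega|+|R-\tilde R|\le\delta .
\]
Then, for some $T>0$, equations \eqref{E:HR} have a unique solution in the gauge \eqref{E:gauge} that takes these data and satisfies
\[
\Theta\in C^0([-T,T],H^r)\cap C^1([-T,T],H^{r-1}).
\]
The solution depends continuously on the data in this space, and it is smooth if the data are.
\end{theorem}

\begin{theorem}\label{T:dS}
Assume \eqref{E:Lambda} with $\Lambda=3H^2$, $H>0$, and let $m^2>2H^2$. For every integer $j\ge2$ there are an integer $N$ and an $\varepsilon_0>0$ with the following property. Consider an initial data set on $\mathbb S^3$ that lies within $\varepsilon_0$, in $H^N$, of the data at $t=0$ of de Sitter space,
\[
g=\tilde g=-dt^2+H^{-2}\cosh^2(Ht)\,\gamma_{\mathbb S^3}.
\]
Then the solution exists on all of $\bR\times\mathbb S^3$, both metrics are causally geodesically complete, and
\begin{equation}\label{E:nohair}
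\|e-f\|_j+\|\omega-\tilde\omega\|_j+\|R^{ab}-H^2f^a\wedge f^b\|_j+\|\tilde R^{ab}-H^2f^a\wedge f^b\|_j\le Ce^{-H|t|}.
\end{equation}
As $t\to+\infty$, and also as $t\to-\infty$, the metrics induced on the slices by $e^{-2H|t|}g$ and $e^{-2H|t|}\tilde g$ converge in $H^j$ to a common Riemannian metric. By decreasing $\varepsilon_0$, one can make the left side of \eqref{E:nohair} uniformly as small as desired, and the limiting metrics as close as desired to those of de Sitter space.
\end{theorem}

Proposition \ref{P:future} gives the corresponding future stability result for any $\Sigma$. Proposition \ref{P:data} constructs an infinite-dimensional family of data, with $g\ne\tilde g$, to which both theorems apply.

Whether \eqref{E:HR} has a well-posed Cauchy problem is a basic question about the theory. The propagation of the constraints was studied in \cite{Koc}, and a BSSN formulation was derived in \cite{TKHM}, where strong hyperbolicity was left open. For massive gravity with a fixed flat reference metric, a dynamical formulation with additional diffusion terms was given in \cite{dRKTW}. For the minimal model of that theory, Ko\.zuszek and Wiseman \cite{KW} proved strong hyperbolicity at Minkowski space, and at generic nearby points and wave vectors; see also \cite{dR}. The late-time behavior of \eqref{E:HR} has been studied for linear perturbations and for homogeneous models \cite{SST,MV,SvS}. We know of no earlier existence theorem for general smooth bimetric data, and of no earlier nonlinear stability theorem. In general relativity, the stability of de Sitter space is due to Friedrich \cite{F86}; see Ringstr\"om \cite{Rin} for general topologies.

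Our strategy is the one used by Bemfica, Disconzi, Rodriguez and Shao \cite{BDRS} for viscous relativistic fluids. Suitable derivatives are promoted to unknowns, the symbol of the resulting first-order system is diagonalized, and a pseudodifferential energy is used. In \cite{BDRS} the eigenvalues are computed explicitly. Here seven physical modes share the light cone when $g=\tilde g$, and in general they split when $g\ne\tilde g$, so we do not try to compute their speeds. We show instead that they are the roots of a \emph{symmetric} matrix polynomial, which has a definite type under \eqref{E:Higuchi}. The main new ingredient is the identity \eqref{E:key} behind this symmetry.

Several other ideas are borrowed. The constraints \eqref{E:alg} are the bimetric form of those found in \cite{DMZ,DSWZ}. Curvature is treated as an independent unknown in \cite{F96,DSWZ}. From Kov\'acs and Reall \cite{KR} we take the device of giving the unphysical modes their own speeds, and the use of a symmetric polynomial to build a symmetrizer. The propagation of constraint violations as waves is in the spirit of \cite{Ded}. The interpolation between decaying low norms and growing high norms follows \cite{FRS}.

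Theorem \ref{T:local} places no restriction on the size of the curvature or of the derivatives of $\Theta$. It does require the two geometries to be close to each other, so it says nothing about strongly screened regimes. We do not treat matter, and we do not claim that the characteristics lie inside either light cone. The bound \eqref{E:Higuchi} makes the constraints nondegenerate, gives the helicity-zero mode positive energy, and makes the massive field decay faster than $e^{-Ht}$.

\section{A first-order system of equations}

The purpose of this section is to replace \eqref{E:HR} by a determined first-order system for $\Theta$, together with constraints that it propagates.

\subsection{Notation}

Let $\mathbb M$ be the Minkowski vector space, with orthonormal basis $v_a$, and let $\Omega^{p,q}$ be the space of $p$-forms with values in $\bigwedge^q\mathbb M$. We multiply by the rule $(\alpha\otimes v)(\beta\otimes w)=(\alpha\wedge\beta)\otimes(v\wedge w)$. Thus
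\[
XY=(-1)^{pp'+qq'}YX\qquad\text{for }X\in\Omega^{p,q},\ Y\in\Omega^{p',q'}.
\]
We write $e=e^av_a\in\Omega^{1,1}$, $\omega=\frac12\omega^{ab}v_av_b\in\Omega^{1,2}$, $R=\frac12R^{ab}v_av_b\in\Omega^{2,2}$, and likewise for $f,\tilde\omega,\tilde R$.

A bivector $\lambda$ acts on $\mathbb M$ by $(\lambda\cdot v)^a=\lambda^a{}_bv^b$, and on $\bigwedge\mathbb M$ as a derivation. This action is the Lie bracket on $\bigwedge^2\mathbb M$ and is trivial on $\bigwedge^4\mathbb M$. It extends to forms by the wedge product. Set
\[
D=d+\omega\,\cdot\,,\qquad \tilde D=d+\tilde\omega\,\cdot\,,\qquad K=\omega-\tilde\omega .
\]
For vector-valued forms, let $\langle X,Y\rangle=X_a\wedge Y^a$.

Let $\iota_v$ be the contraction of $\bigwedge\mathbb M$ with $v\in\mathbb M$. For $u\in\Omega^{1,1}$ define $\sigma_u=u^a\wedge\iota_{v_a}:\Omega^{p,q}\to\Omega^{p+1,q-1}$. These operators commute with each other, $\sigma_ee=0$, and $\sigma_ef=-\sigma_fe=\langle e,f\rangle$. For $X\in\Omega^{p,q}$ we have
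\[
\sigma_u(XY)=(\sigma_uX)Y+(-1)^{p+q}X\sigma_uY,\qquad \sigma_uX=-(-1)^pX\cdot u\quad\text{if }q=2 .
\]
Since $\Omega^{3,5}=0$, we obtain a rule that will be used repeatedly:
\begin{equation}\label{E:parts}
(\sigma_uX)Y=-(-1)^{p+q}X\sigma_uY\qquad\text{if }Y\in\Omega^{3-p,5-q}.
\end{equation}

The coframe $e$ identifies $\Omega^{1,1}$ with endomorphisms, and $\sigma_eX=0$ means that $X$ is symmetric. We identify $\Omega^{4,4}$ with scalars so that $e^4=24$. Then $e^{4-n}X^n=n!\,(4-n)!\,s_n(X)$. Put
\[
\cP=\sum_{n=0}^4\frac{\beta_n\,e^{4-n}f^n}{n!\,(4-n)!},\qquad Q=\cP_{ef}=\tfrac12\beta_1e^2+\beta_2ef+\tfrac12\beta_3f^2,
\]
where the subscripts $e,f$ on $\cP$ and $Q$ denote partial derivatives of these polynomials. If $\sigma_ef=0$, the endomorphism $f$ is $E$. For symmetric $X$ we then have $ReX=-\tr(g^{-1}GX)$ and $\cP_eX=\sum\beta_n\tr(Y_n(E)X)$. Hence \eqref{E:HR} takes the tetrad form \cite{HiR}
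\begin{equation}\label{E:tetrad}
Re=\cP_e,\qquad \tilde Rf=\kappa\cP_f .
\end{equation}

Let $\ff_a$ be the frame dual to $f^a$, so that $\ff_0=\partial_t$. Every form splits as $X=X_s+dt\wedge X_t$, where the \emph{spatial part} $X_s$ and the \emph{time part} $X_t$ do not contain $dt$. Then
\[
(dX)_t=\partial_tX_s-d_sX_t,
\]
where $d_s$ is the exterior derivative on the slices. Finally, for $u\in\Omega^{1,1}$, the operator $u\star X=u^a\wedge(\ff_a\hook X)$ is a derivation of the algebra of forms, and $u\star f=u$.

\subsection{The constraints}

From now on the six entries of $\Theta$ are independent unknowns, subject only to \eqref{E:gauge}. The residuals of the structure equations are
\begin{equation}\label{E:struct}
\begin{aligned}
\cT&=De,&\cZ&=d\omega+\tfrac12\omega\cdot\omega-R,&\cB&=DR,\\
\tilde\cT&=\tilde Df,&\tilde\cZ&=d\tilde\omega+\tfrac12\tilde\omega\cdot\tilde\omega-\tilde R,&\tilde\cB&=\tilde D\tilde R .
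\end{aligned}
\end{equation}
The algebraic constraints are
\begin{equation}\label{E:alg}
\begin{gathered}
\Phi=\sigma_ef,\qquad \cK=\sigma_e\sigma_fK,\qquad \cV=QK,\\
\cS=(K\cdot f)Q_fK+Q\big(R-\tilde R+\tfrac12K\cdot K\big),\\
\cG=Re-\cP_e,\qquad \cH=\sigma_eR,\qquad \tilde\cG=\tilde Rf-\kappa\cP_f,\qquad \tilde\cH=\sigma_f\tilde R .
\end{gathered}
\end{equation}
We regard $\cV\in\Omega^{3,4}$ as a scalar three-form.

\begin{lemma}\label{L:identities}
For every $\Theta$ of class $C^1$ we have, in the sense of distributions,
\[
D\cT=\cZ\cdot e-\cH,\qquad D\cZ=-\cB,\qquad D\cB=\cZ\cdot R,\qquad D\cH=-\cB\cdot e-R\cdot\cT,
\]
together with the four analogous identities for $f$, and
\begin{align*}
d\Phi&=\langle\cT,f\rangle-\langle e,\tilde\cT\rangle-\cK,\\
d\cK&=\langle\cT,K\cdot f\rangle+\langle e,K\cdot\tilde\cT\rangle-\langle e,(\cZ-\tilde\cZ)\cdot f\rangle+\sigma_f\cH-\sigma_e\tilde\cH,\\
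d\cV&=(\cT Q_e+\tilde\cT Q_f)K+Q(\cZ-\tilde\cZ)+\cS,\\
D\cG&=\cB e+R\cT-\cT\cP_{ee}-\tilde\cT Q-\sigma_f\cV-\Phi Q_eK,\\
\tilde D\tilde\cG&=\tilde\cB f+\tilde R\tilde\cT-\kappa\big(\tilde\cT\cP_{ff}+\cT Q-\sigma_e\cV+\Phi Q_fK\big).
\end{align*}
Moreover,
\begin{equation}\label{E:syzygy}
\sigma_e\cG=\cH e-\Phi Q,\qquad \sigma_f\tilde\cG=\tilde\cH f+\kappa\Phi Q .
\end{equation}
\end{lemma}

\begin{proof}
The first line follows from $D^2=(\cZ+R)\,\cdot\,$, the Bianchi identity $D(\cZ+R)=0$, and $R\cdot R=0$. For the rest, apply the Leibniz rules and substitute
\begin{gather*}
Df=\tilde\cT+K\cdot f,\qquad \tilde De=\cT-K\cdot e,\\
DK=\cZ-\tilde\cZ+R-\tilde R+\tfrac12K\cdot K,\qquad \tfrac12(K\cdot K)\cdot f=K\cdot(K\cdot f),\\
Q(K\cdot f)=\sigma_f\cV+\Phi Q_eK,\qquad Q(K\cdot e)=\sigma_e\cV-\Phi Q_fK .\qedhere
\end{gather*}
\end{proof}

For a solution of \eqref{E:HR}, the residuals \eqref{E:struct} vanish, and so do $\Phi,\cG,\tilde\cG,\cH,\tilde\cH$. The map $\sigma_f$ is injective on $\Omega^{3,4}$. The lemma therefore gives $\cK=0$, $\cV=0$ and $\cS=0$.

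\begin{definition}\label{D:data}
An \emph{initial data set} is a value of $\Theta$ along $\{t=0\}$, satisfying \eqref{E:gauge} and with $f$ a coframe, for which the quantities \eqref{E:alg} and the spatial parts of \eqref{E:struct} vanish.
\end{definition}

By \eqref{E:syzygy}, the constraints \eqref{E:alg} are not independent, and we now select an independent set. Let $\theta^a$ be the $g$-orthonormal coframe obtained from $f^0,\dots,f^3$ by the Gram--Schmidt process, and let $n_a$ be its dual frame. The $n_I$ are tangent to the slices. Put $w_a=e(n_a)\in\mathbb M$ and $\epsilon_a=n_a\hook(\theta^0\theta^1\theta^2\theta^3)$, and write
\[
\cG=\cG^{ab}\epsilon_a\,\iota_{w_b}(w_0w_1w_2w_3),\qquad \cH=\cH^{ab}\epsilon_aw_b,\qquad \Gamma^{ab}=\cG^{ab}+\ii\cH^{ab}.
\]
The first identity in \eqref{E:syzygy} says that, up to sign and up to terms linear in $\Phi$, the bivector $\cH^{[ab]}$ is the Hodge dual of $\cG^{[ab]}$. Thus, for one fixed choice of sign,
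\begin{equation}\label{E:selfdual}
\Gamma^{[IJ]}=\pm\ii\,\epsilon^{IJL}\Gamma^{[0L]}+O(\Phi).
\end{equation}
It follows that $\Gamma$ is a linear function of $\Phi$ and the $13$ complex quantities
\[
\psi=\Gamma^{00},\qquad y^I=\Gamma^{0I},\qquad p^I=\Gamma^{I0}-\tfrac12y^I,\qquad q^{IJ}=\Gamma^{(IJ)}-\tfrac12\delta^{IJ}\psi .
\]
Note that $\psi$ and $y$ are the components of $\cG_s$ and $\cH_s$. Define $\tilde\psi,\tilde y,\tilde p,\tilde q$ in the same way from $\tilde\cG,\tilde\cH$, using $f^a$ and $v_a$. Let $c=(c_s,c_t)$, where
\begin{align*}
c_s&=(\Phi_s,\cK_s,\cV_s,\psi,y,\tilde\psi,\tilde y)\in\bR^{21},\\
c_t&=(\Phi_t,\cK_t,\cV_t,\cS,p,q,\tilde p,\tilde q)\in\bR^{46}.
\end{align*}
Then $c$ is a smooth function of the vector $z\in\bR^{112}$ formed by the components of $(e,K,R,\tilde R)$ in the coframe $f^a$. Each quantity in \eqref{E:alg} is linear in $c$, with coefficients that are smooth in $z$. The time parts $z_t$ account for $4+6+18+18=46$ components of $z$.

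A \emph{Weyl tensor} is an element $W\in\Omega^{2,2}$ with $\sigma_eW=0$ and $We=0$. We call $z$ an \emph{Einstein state} if $e=f$, $K=0$, $R=\tilde R$, and $R-\frac\Lambda6e^2$ is a Weyl tensor. At such a state, $c=0$ by \eqref{E:Lambda}, and
\[
Q=\tfrac12\mu e^2,\qquad Re=\tfrac\Lambda6e^3 .
\]
Since $u\,\star$ is a derivation, these relations give
\begin{equation}\label{E:uR}
e^2(u\star R)=u\star(e^2R)-2ueR=\tfrac\Lambda3e^3u .
\end{equation}

The constraints \eqref{E:alg} are built from wedge products. If every field $X$ is varied by $u\star X$, each constraint therefore varies by $u\,\star$ applied to itself. This variation vanishes when $c=0$. We refer to this fact as \emph{covariance}.

\begin{lemma}\label{L:manifold}
At an Einstein state, the following hold.

\noindent(i) A variation with $\delta f=0$ and $\delta e=u$ satisfies $\delta c=0$ if and only if $u$ is symmetric and trace-free, $\delta K_{cab}$ has no trace and no totally antisymmetric part, and
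\[
W=\delta R-u\star R+\tfrac12\mu eu,\qquad \tilde W=\delta\tilde R-\tfrac12\kappa\mu eu
\]
are Weyl tensors.

\noindent(ii) The map $c$ is a submersion, and $\partial c_t/\partial z_t$ is invertible.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_e$. Using covariance for $\cG$ and $\cH$, and \eqref{E:uR} for $\cS$, we find
\begin{gather*}
\delta\Phi=-\sigma u,\qquad \delta\cK=\sigma^2\delta K,\qquad \delta\cV=\tfrac12\mu e^2\delta K,\\
\delta\cG=We,\quad \delta\cH=\sigma W-\tfrac12\mu e\sigma u,\quad \delta\tilde\cG=\tilde We,\quad \delta\tilde\cH=\sigma\tilde W+\tfrac12\kappa\mu e\sigma u,\\
\delta\cS=\tfrac12\mu e^2(W-\tilde W)-\tfrac14\mu\big(m^2-\tfrac23\Lambda\big)e^3u .
\end{gather*}
Together with \eqref{E:Higuchi}, this proves (i). The kernel of $c'$ has dimension $9+16+10+10=112-67$, so $c$ is a submersion.

Suppose that a variation has zero spatial part and $\delta c_t=0$. Then $\delta c_s=0$ as well, so (i) applies. A symmetric trace-free $u$ with $u_s=0$ vanishes. The two conditions on $\delta K$ then force $\delta K_{0IJ}=0$ and $\delta K_{00I}=0$. Finally, a Weyl tensor is determined by its spatial part. Hence the variation is zero.
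\end{proof}

\subsection{The reduced system}

Fix a compact set of Einstein states. The phrase ``$z$ near the Einstein states'' will refer to a sufficiently small neighborhood of this set. There $\cU=\{c=0\}$ is a manifold. Let $\varpi$ be the nearest point projection onto $\cU$, so that $z-\varpi(z)=O(c)$. For a vector field $\nu$, define
\[
\nu[c]:=c'(\varpi(z))\,\nu(z)=\nu(c)+O(c)\,\nu(z).
\]
The projection is inserted so that we need to study the symbol only on $\cU$. The \emph{reduced system} is
\begin{subequations}\label{E:reduced}
\begin{gather}
\cT_t=\tilde\cT_t=0,\qquad \cZ_t=\tilde\cZ_t=0,\qquad \cB_t=\tilde\cB_t=0,\label{E:red1}\\
\partial_t[\cS]=0,\qquad \partial_t[p]=\partial_t[\tilde p]=0,\qquad \partial_t[q]=\partial_t[\tilde q]=0,\label{E:red2}\\
\partial_t[X_t]=\tfrac9{16}\textstyle\sum_I\ff_I\hook\ff_I[X_s]\qquad\text{for }X=\Phi,\cK,\cV .\label{E:red3}
\end{gather}
\end{subequations}
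The equations $\tilde\cT_t=0$ and $\tilde\cZ_t=0$ read
\[
\partial_tf^I=\tilde\omega^I{}_0=:k^I{}_Jf^J,\qquad \partial_t\tilde\omega_s=\tilde R_t .
\]
(The $v_0$ component of $\tilde\cT_t$ vanishes identically.) The other equations in \eqref{E:red1} give the time derivatives of $e_s,\omega_s,R_s,\tilde R_s$. By Lemma \ref{L:manifold}(ii), equations \eqref{E:red2} and \eqref{E:red3} then determine $\partial_tz_t$. In local coordinates, \eqref{E:reduced} is therefore a determined quasilinear system
\[
\partial_t\Theta=\sA^i(\Theta)\partial_i\Theta+\text{(terms without derivatives)}.
\]
Its symbol is $\sA=\sA^i\xi_i$. A \emph{symmetrizer} is a positive definite symmetric matrix $S$, smooth in $\Theta$ and in $\xi\ne0$ and homogeneous of degree zero in $\xi$, such that $S\sA$ is symmetric. We measure $|\xi|$ with $\tilde g$.

\begin{lemma}\label{L:subsidiary}
Let $\Theta$ be a $C^1$ solution of \eqref{E:reduced}. Let $\sY'$ denote the spatial parts of the residuals \eqref{E:struct}, and put $\sY=(\sY',c)$. Then
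\begin{equation}\label{E:subsidiary}
\partial_t\sY'=O(\sY),\qquad \partial_tc=\sM^i(\Theta)\partial_ic+O(\sY).
\end{equation}
Here $O(\sY)$ is linear in $\sY$, with coefficients that are smooth functions of $\Theta$ and its first derivatives. For $z$ near the Einstein states, $\sM=\sM^i\xi_i$ has a symmetrizer. At an Einstein state and for $|\xi|=1$, its eigenvalues belong to $\{0,\pm\frac14,\pm\frac12,\pm\frac34\}$.
\end{lemma}

\begin{proof}
By \eqref{E:red1}, the right side of every differential identity in Lemma \ref{L:identities} is $O(\sY)$. The time parts of the identities for the residuals give the first equation.

By \eqref{E:red2}, the time derivatives of $\cS,p,q,\tilde p,\tilde q$ are $O(\sY)$. For $X=\Phi,\cK,\cV$, the identity for $dX$ and equation \eqref{E:red3} give a system with symbol
\[
(X_s,X_t)\mapsto\big(\xi\wedge X_t,\ \tfrac9{16}\,\xi\hook X_s\big).
\]
This is symmetric after $X_t$ is rescaled, and its eigenvalues are among $0,\pm\frac34|\xi|$. We call all the variables considered so far the first group.

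The identities for $D\cG$ and $D\cH$ say that $n_a(\Gamma^{ab})=O(\sY)$. Since $\Gamma^{[0L]}=\frac14y^L-\frac12p^L$, equation \eqref{E:selfdual} turns this into
\[
n_0\psi+\tfrac12n_Iy^I\equiv0,\qquad n_0y^J+\tfrac12n_J\psi\pm\tfrac\ii4\epsilon^{IJL}n_Iy^L\equiv0,
\]
modulo $O(\sY)$ and spatial derivatives of $p,q,\Phi$. The symbol of this system is Hermitian. When $e=f$, its eigenvalues are $\pm\frac12|\xi|$ and $\pm\frac14|\xi|$. The same holds for $(\tilde\psi,\tilde y)$, and the two systems are not coupled to each other in the principal part. Together they form the second group.

Thus $\sM$ is block triangular, and its two diagonal blocks are symmetrizable and have disjoint spectra. Solving a Sylvester equation removes the off-diagonal block by a smooth conjugation.
\end{proof}

\section{Diagonalization}

We now analyze the symbol of the reduced system.

\begin{proposition}\label{P:symmetrizer}
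Assume \eqref{E:Lambda} and \eqref{E:Higuchi}. For $z$ near the Einstein states, and for arbitrary $f_s$ and $\tilde\omega_s$, the symbol $\sA$ has a symmetrizer. In particular, it has real eigenvalues and a basis of eigenvectors.
\end{proposition}

\begin{proof}
The system does not depend on the choice of coordinates on $\Sigma$, and $\tilde\omega_s$ does not enter $\sA$ except through $z$. We may therefore assume that $f^I=dx^I$ at the point considered, and that $|\xi|=1$.

Let $V$ be a variation of the coordinate components of $\Theta$, and put $\delta c(V)=c'(\varpi(z))\delta z$. The vector $\sA V$ is determined as follows. Its $f$ and $\tilde\omega$ entries vanish, its other entries satisfy
\begin{equation}\label{E:symbol}
(\sA V)_s=\xi\wedge V_t,
\end{equation}
and $\delta c_t(\sA V)$ equals the $c_t$ part of $\sM\,\delta c(V)$. If $\delta f=0$, then $\sA V$ and $\delta c(V)$ depend on $z$ only through $\varpi(z)$. Steps 1--3 concern only such variations, so in those steps we take $z\in\cU$.

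\smallskip
\noindent\emph{Step 1: a symmetric form.} For a covector $\zeta=\tau\,dt+\xi$, define $\zeta',\tilde\zeta\in\mathbb M$ by $\sigma_e\zeta'=\zeta=\sigma_f\tilde\zeta$. Write $\iota=\iota_{\zeta'}$, so that $\iota e=\zeta$ and $\iota f=\sigma_f\zeta'$. Since $\Phi=0$, we have $(\zeta\zeta')\star e=\zeta\tilde\zeta$. Also, $\sigma_e$ and $\sigma_f$ annihilate every polynomial in $e$ and $f$.

A \emph{potential} is a quadruple $\xx=(h,\tilde h,A,\pi)$, where $h,\tilde h\in\Omega^{1,1}$ satisfy $\sigma_eh=\sigma_f\tilde h=0$, $A$ is a covector, and $\pi\in\bR$. We identify $h$ and $\tilde h$ with symmetric two-tensors by means of $e$ and $f$, respectively. For $e$ near $f$, the map $\sigma_e\sigma_f:\Omega^{0,2}\to\Omega^{2,0}$ is invertible. We define $\lambda\in\Omega^{0,2}$ by
\begin{equation}\label{E:lambda}
\zeta A=-\sigma_e\sigma_f\lambda-\pi\,\iota\sigma_eK .
\end{equation}
To $\xx$ we associate the variation $V(\zeta)\xx$ given by $\delta f=0$, $\delta\tilde\omega=0$ and
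\begin{equation}\label{E:wave}
\begin{aligned}
\delta e&=-\pi\zeta\tilde\zeta,&\delta K&=\zeta\lambda-\pi(\zeta\zeta')\star K,\\
\delta R&=\zeta\zeta'h-\pi(\zeta\zeta')\star R,\quad&\delta\tilde R&=\zeta\tilde\zeta\tilde h .
\end{aligned}
\end{equation}
It is quadratic in $\zeta$, and $\zeta\wedge V(\zeta)\xx=0$. By covariance, the variation of the constraints can equally be computed from
\[
\delta e=0,\quad \delta f=\pi\zeta\zeta',\quad \delta K=\zeta\lambda,\quad \delta R=\zeta\zeta'h,\quad \delta\tilde R=\zeta\tilde\zeta\tilde h+\pi(\zeta\zeta')\star\tilde R .
\]
We use \eqref{E:wave} for $\tilde\cG$ and $\tilde\cH$, and the second form for the others. This gives $\delta\Phi=\delta\cH=\delta\tilde\cH=0$. By \eqref{E:lambda}, it also gives $\delta\cK=\zeta(\sigma_e\sigma_f\lambda+\pi\iota\sigma_eK)=0$. The remaining variations are
\begin{align*}
\delta\cG&=\zeta\zeta'(he-\pi Q),&\delta\cV&=\zeta(Q\lambda+\pi\zeta'Q_fK),\\
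\delta\tilde\cG&=\zeta\tilde\zeta(\tilde hf+\kappa\pi Q),&\delta\cS&=Q(\zeta\zeta'h-\zeta\tilde\zeta\tilde h)+\Xi(\lambda)+\pi\,\chi(\zeta).
\end{align*}
Here $\chi$ is a scalar quadratic form, and the contribution of $\delta K$ is
\[
\Xi(\lambda)=\zeta\big[(\lambda\cdot f)Q_fK-(K\cdot f)Q_f\lambda+Q(\lambda\cdot K)\big].
\]
Bivectors act trivially on $\Omega^{3,4}$, so $Q(\lambda\cdot K)=-(\lambda\cdot e)Q_eK-(\lambda\cdot f)Q_fK$. Hence
\[
\Xi(\lambda)=\zeta(\sigma_e\lambda)Q_eK-\zeta(\sigma_fK)Q_f\lambda .
\]

Given a second potential $\xx_1$, set
\[
b(\zeta;\xx_1,\xx)=-h_1\,\delta\cG-\kappa^{-1}\tilde h_1\,\delta\tilde\cG-A_1\,\delta\cV+\pi_1\,\delta\cS .
\]
We claim that $b$ is symmetric in $\xx_1$ and $\xx$. The terms that contain $h,\tilde h,h_1$ or $\tilde h_1$ are symmetric, because elements of $\Omega^{1,1}$ commute. By \eqref{E:lambda}, the other terms are, apart from a multiple of $\pi_1\pi$,
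\[
-(\sigma_e\sigma_f\lambda_1)Q\lambda-\pi(\sigma_e\sigma_f\lambda_1)\zeta'Q_fK+\pi_1\big(\Xi(\lambda)-(\iota\sigma_eK)Q\lambda\big).
\]
Applying \eqref{E:parts} to $\sigma_e$, and then instead to $\sigma_f$, shows that the first term equals both $(\sigma_f\lambda_1)Q\sigma_e\lambda$ and $(\sigma_e\lambda_1)Q\sigma_f\lambda$. It is therefore symmetric. The claim thus reduces to the identity
\begin{equation}\label{E:key}
-(\sigma_e\sigma_f\lambda)\zeta'Q_fK+(\iota\sigma_eK)Q\lambda=\Xi(\lambda).
\end{equation}
For the first term in \eqref{E:key}, we apply \eqref{E:parts} to $\sigma_e$ and then to $\sigma_f$, and use $\cK=0$:
\begin{align*}
-(\sigma_e\sigma_f\lambda)\zeta'Q_fK&=(\sigma_f\lambda)\big(\zeta Q_fK-\zeta'Q_f\sigma_eK\big)\\
&=-\zeta(\sigma_fK)Q_f\lambda+\lambda(\iota f)Q_f\sigma_eK .
\end{align*}
For the second term, we expand $\iota\big((\sigma_eK)Q\lambda\big)=0$. We then use $Q\sigma_eK=\sigma_e\cV=0$ and \eqref{E:parts}:
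\begin{align*}
(\iota\sigma_eK)Q\lambda&=(\sigma_eK)\big(\zeta Q_e\lambda+(\iota f)Q_f\lambda+Q\,\iota\lambda\big)\\
&=\zeta(\sigma_e\lambda)Q_eK-\lambda(\iota f)Q_f\sigma_eK .
\end{align*}
Adding the two expressions proves \eqref{E:key}.

Call a potential \emph{pure gauge} if $\pi=0$, $A$ is a multiple of $\zeta$, and each of $h,\tilde h$ is a symmetrized product of $\zeta$ with a covector. Such potentials lie in the kernel of $b$. Let $\mathbb X\cong\bR^{16}$ be the space of potentials for which $h,\tilde h,A$ have no $dt$ components. If $\tau\ne0$, then $\mathbb X$ is a complement of the pure gauge potentials, and $V(\zeta)$ is injective on $\mathbb X$. Denote the matrix of $b$ on $\mathbb X$ by
\[
P(\tau)=P_2\tau^2+P_1\tau+P_0 .
\]
Its coefficients are real and symmetric, and they depend smoothly on $(z,\xi)$.

Suppose that $\tau\ne0$ and $P(\tau)\xx=0$. Then $b(\zeta;\xx_1,\xx)=0$ for every potential $\xx_1$. Hence $\delta\cV=0$ and $\delta\cS=0$, and the symmetric parts of $\delta\cG$ and $\delta\tilde\cG$ vanish. Their antisymmetric parts vanish by \eqref{E:syzygy}. Thus $V=V(\zeta)\xx$ satisfies $\delta c(V)=0$. Moreover, $\zeta\wedge V=0$ gives $\xi\wedge V_s=0$ and $\tau V_s=\xi\wedge V_t$. By \eqref{E:symbol} and Lemma \ref{L:manifold}(ii), we conclude that
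\begin{equation}\label{E:eigen}
\sA V=\tau V .
\end{equation}

\smallskip
\noindent\emph{Step 2: the form at an Einstein state.} Here $2\lambda_{ab}=\zeta_aA_b-\zeta_bA_a$, and \eqref{E:uR} gives $\chi(\zeta)=-\frac16\mu\Lambda e^3\zeta\zeta'$. Let $\zeta^2=\zeta_a\zeta^a$, and put
\[
h^{(1)}=h-\tfrac12\mu\pi e,\qquad h^{(2)}=\tilde h+\tfrac12\kappa\mu\pi e .
\]
Completing squares, we obtain
\begin{equation}\label{E:bvac}
b(\zeta;\xx,\xx)=b_0(h^{(1)})+\kappa^{-1}b_0(h^{(2)})+\tfrac\mu2\big(\zeta^2A_aA^a-(\zeta_aA^a)^2\big)+\tfrac32\mu\big(m^2-\tfrac23\Lambda\big)\zeta^2\pi^2,
\end{equation}
where
\[
b_0(h)=-e\zeta\zeta'hh=\zeta^2\big(\tr h^2-(\tr h)^2\big)+2(\tr h)\,h(\zeta,\zeta)-2h^2(\zeta,\zeta).
\]
For $\tau\ne0$ we may add a pure gauge potential to make $h^{(1)}$ and $h^{(2)}$ spatial. This is an invertible change of variables on $\mathbb X$ that is smooth in $\tau$. Taking $\zeta=dt$ in \eqref{E:bvac} shows that $P_2$ is invertible.

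Next take $\xi=dx^3$. For a spatial tensor $h$, let $\mathring h$ be the trace-free part of its restriction to the $(x^1,x^2)$ plane, and let $l=h_{11}+h_{22}$. Then
\[
b_0(h)=(1-\tau^2)\big(|\mathring h|^2-\tfrac12l^2\big)-2\tau^2(h_{13}^2+h_{23}^2)+2\tau^2l\,h_{33}.
\]
The terms in $A$ are $\frac\mu2\big((1-\tau^2)(A_1^2+A_2^2)-\tau^2A_3^2\big)$. Hence the only nonzero roots of $\det P$ are $\tau=\pm1$, and each has multiplicity seven. The kernel of $P(\pm1)$ has dimension seven, with coordinates $\mathring h^{(1)},\mathring h^{(2)},A_1,A_2,\pi$. On this kernel, $\partial_\tau P$ is $\mp2$ times
\[
|\mathring h^{(1)}|^2+\kappa^{-1}|\mathring h^{(2)}|^2+\tfrac\mu2(A_1^2+A_2^2)+\tfrac32\mu\big(m^2-\tfrac23\Lambda\big)\pi^2 .
\]
This form is positive definite by \eqref{E:Higuchi}.

\smallskip
\noindent\emph{Step 3: the physical modes.} For $z\in\cU$ near the Einstein states, consider the following matrices on $\mathbb X\times\mathbb X$:
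\[
\mathsf C=\begin{bmatrix}0&I\\-P_2^{-1}P_0&-P_2^{-1}P_1\end{bmatrix},\qquad
\mathsf H=\begin{bmatrix}P_1&P_2\\P_2&0\end{bmatrix}.
\]
Both $\mathsf H$ and $\mathsf H\mathsf C=\operatorname{diag}(-P_0,P_2)$ are symmetric. The eigenvectors of $\mathsf C$ are the vectors $(\xx,\tau\xx)$ with $P(\tau)\xx=0$. On such a vector, the quadratic form $\mathsf H$ takes the value $\xx\cdot\partial_\tau P(\tau)\xx$.

Let $\mathbb Y_\pm$ be the spectral subspace of $\mathsf C$ for the eigenvalues near $\pm1$. It has dimension seven and is smooth in $(z,\xi)$. By Step 2, $\mp\mathsf H$ is positive definite on $\mathbb Y_\pm$ at Einstein states, and hence also nearby. Therefore $\mathsf C|_{\mathbb Y_\pm}$ is self-adjoint for a smooth inner product. In particular it is diagonalizable, with real eigenvalues.

Write $V(\tau\,dt+\xi)=V_0+\tau V_1+\tau^2V_2$, and let $\mathrm{pr}$ be the projection of $\mathbb X\times\mathbb X$ onto its first factor. The smooth map
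\[
\mathsf T=V_0\,\mathrm{pr}+V_1\,\mathrm{pr}\,\mathsf C+V_2\,\mathrm{pr}\,\mathsf C^2
\]
sends an eigenvector $(\xx,\tau\xx)$ to $V(\zeta)\xx$. By \eqref{E:eigen} and the injectivity of $V(\zeta)$, the map $\mathsf T$ is injective on $\mathbb Y_\pm$ and satisfies $\sA\mathsf T=\mathsf T\mathsf C$ there. Consequently $\cN_\pm=\mathsf T\mathbb Y_\pm$ is a seven-dimensional invariant subspace of $\sA$, with eigenvalues near $\pm1$. On it, $\sA$ is self-adjoint for a smooth inner product.

\smallskip
\noindent\emph{Step 4: the remaining modes.} Now let $z$ be any point near the Einstein states, and let $\cN_\pm$ be the spaces constructed at $\varpi(z)$. Let $\cN$ be the space of variations such that
\begin{gather*}
\delta f=0,\qquad \delta\tilde\omega=0,\qquad \xi\wedge V_s=0,\qquad \delta\cS=\delta p=\delta q=\delta\tilde p=\delta\tilde q=0,\\
\xi\hook\delta X_t=0\quad\text{for }X=\Phi,\cK,\cV .
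\end{gather*}
Since $\xi\wedge\xi=0$ and $\xi\hook\xi\hook\,=0$, the range of $\sA$ is contained in $\cN$. Furthermore,
\begin{equation}\label{E:intertwine}
\delta c(\sA V)=\sM\,\delta c(V)\qquad\text{for }V\in\cN,
\end{equation}
with $\sM$ evaluated at $\varpi(z)$. For the $c_t$ rows this holds by definition. The $c_s$ rows of \eqref{E:subsidiary} come from Lemma \ref{L:identities}. Evaluate those identities at a point with state $\varpi(z)$, where $\partial_i\Theta=\xi_iV$ and $\partial_t\Theta=\sA V$. By \eqref{E:symbol} and $\xi\wedge V_s=0$, these derivatives drop out of the residuals \eqref{E:struct}. Comparing the terms linear in $V$ gives \eqref{E:intertwine}.

Suppose first that $z$ is an Einstein state, and let $\cN_0=\cN\cap\ker\delta c$. We bound its dimension using Lemma \ref{L:manifold}(i).
\begin{itemize}
\item The tensor $u$ is symmetric and trace-free, with $u_{Ia}=\xi_I\alpha_a$ for some $\alpha$. This leaves two parameters.
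\item We have $\delta K_{Iab}=\xi_I\lambda_{ab}$, with $\xi_{[I}\lambda_{JL]}=0$ and $\xi^I\lambda_{I0}=0$, and $\delta K_t$ is determined by $\delta K_s$. This leaves four parameters.
\item Since $u_s$ is divisible by $\xi$, we have $\xi\wedge W_s=\xi\wedge\tilde W_s=0$. So the electric and magnetic parts of $W$ and $\tilde W$ are transverse to $\xi$. This leaves eight parameters.
\end{itemize}
Thus $\dim\cN_0\le14$, and $\cN_0=\cN_+\oplus\cN_-$.

The matrix $\sM$ has no null vector in $\delta c(\cN)$. Indeed, for $X=\Phi,\cK,\cV$, the elements of $\delta c(\cN)$ satisfy $\xi\wedge X_s=0$ and $\xi\hook X_t=0$. A null vector also satisfies $\xi\hook X_s=0$ and $\xi\wedge X_t=0$. Its first group of components therefore vanishes, and $\sM$ is invertible on the second group. By \eqref{E:intertwine} and Lemma \ref{L:subsidiary}, the eigenvalues of $\sA$ on $\cN/\cN_0$ lie in $\{\pm\frac14,\pm\frac12,\pm\frac34\}$.

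For $z$ near the Einstein states, the spectrum of $\sA$ therefore splits into separated groups: near $0$, near $\{\pm\frac14,\pm\frac12,\pm\frac34\}$, and near $\pm1$. Let $\cE_0,\cE_*,\cE_\pm$ be the corresponding spectral subspaces, which are smooth in $(z,\xi)$. We have
\[
\cE_*\oplus\cE_+\oplus\cE_-\subset\operatorname{ran}\sA\subset\cN .
\]
At Einstein states the two ends are equal, because $\sA$ is invertible on $\cN$. The dimension of $\cN$ is upper semicontinuous, so they are equal nearby as well. It follows that $\sA=0$ on $\cE_0$.

By dimension, $\cE_\pm=\cN_\pm$, and on these spaces we use the inner products of Step 3. The map $\delta c$ is injective on $\cE_*$ at Einstein states, and hence nearby. By \eqref{E:intertwine}, it pulls back the symmetrizer of $\sM$ to an inner product on $\cE_*$ for which $\sA$ is self-adjoint. On $\cE_0$ we take the Euclidean inner product. Declaring the four subspaces to be orthogonal gives the symmetrizer.
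\end{proof}

\section{Energy estimates}

\subsection{Preliminaries}

We use two standard facts about systems with a symmetrizer. They are usually stated on $\bR^n$ or $\mathbb T^n$, and they pass to closed manifolds by a partition of unity.

\smallskip
\noindent\textbf{(A)} (\cite[Theorem 1.4]{M14}.) Consider the linear system
\[
\partial_tV=\sA^i(t,x)\partial_iV+\mathsf B(t,x)V+\varrho,
\]
with $\sA^i$ Lipschitz and $\mathsf B$ bounded. Suppose that it has a uniformly positive symmetrizer that, together with all its $\xi$ derivatives, is bounded and Lipschitz in $(t,x)$ on $|\xi|=1$. Then every solution in $C^0([0,T],L^2)$ satisfies
\[
\|V(t)\|_0\le C_1e^{C_1t}\|V(0)\|_0+C_1\int_0^te^{C_1(t-t')}\|\varrho(t')\|_0\,dt' .
\]
The constant $C_1$ depends only on the bounds just listed.

\smallskip
\noindent\textbf{(B)} (\cite[Chapter 7]{M08}, \cite[Chapter 5]{Tay}; for continuous dependence see also \cite{ABITZ}.) Consider a quasilinear first-order system on $\Sigma$ with smooth coefficients, which has a symmetrizer when the unknown lies in an open set $\mathcal O$. Let $r>5/2$. Then $H^r$ data with values in $\mathcal O$ give a unique local solution in $C^0H^r\cap C^1H^{r-1}$, which is smooth if the data are. The solution can be continued as long as it remains bounded in $C^1$ and stays in a compact subset of $\mathcal O$. If it exists on $[0,T]$, then so do the solutions with nearby data, and they depend continuously on the data.

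\subsection{Main estimates}

In this subsection $\Lambda=3H^2$, with $H>0$. Fix a smooth coframe $\vartheta^I$ on $\Sigma$, and let $\nabla_I$ be the dual vector fields, acting on components. Given $a_0\ge1$, write
\[
f^I=a(t)F^I{}_J\vartheta^J,\qquad a(t)=a_0e^{Ht}.
\]
Let $\Psi$ be the list of components, in the coframe $f^a$, of
\[
e-f,\quad K,\quad R-\tfrac12H^2f^2,\quad \tilde R-\tfrac12H^2f^2,\quad \tilde\omega^I{}_0-Hf^I,\quad \tilde\omega^{IJ}.
\]
Put $U=(F-I,\Psi)$. On a flat torus with $\vartheta^I=dx^I$, the value $U=0$ is de Sitter space in its flat slicing.

In these variables, every spatial derivative and every term containing $d\vartheta$ carries a factor $a^{-1}$. Let $\mathfrak e$ denote any expression of the form
\[
a^{-1}\big(\mathfrak a^I(U)\nabla_IU+\mathfrak b(x,U)\big)
\]
with $\mathfrak a^I$ and $\mathfrak b$ smooth. The reduced system and the constraints become
\begin{equation}\label{E:expanding}
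\partial_tF=(k-H)F,\qquad \partial_t\Psi=\mathsf G(\Psi)+\mathfrak e,\qquad \sY=\mathsf D(\Psi)+\mathfrak e .
\end{equation}
Here $\mathsf G$ and $\mathsf D$ are smooth and vanish at $0$. They are the expressions obtained for spatially homogeneous fields on a flat torus.

The first estimate allows exponential growth, but at a rate that does not depend on the number of derivatives.

\begin{proposition}\label{P:high}
There is a constant $C_0$ with the following property. For each integer $N\ge3$ there are $\eta_N>0$ and $C_N$ such that every $H^N$ solution of the reduced system with $a_0^{-1}+\|U(t)\|_{C^1}\le\eta_N$ on $[0,T]$ satisfies
\[
\|U(t)\|_N\le C_Ne^{C_0t}\big(\|U(0)\|_N+a_0^{-1}\big),\qquad 0\le t\le T .
\]
\end{proposition}

\begin{proof}
Write the system as
\[
\partial_tU=a^{-1}\big(\sA^I(U)\nabla_IU+\mathfrak b(x,U)\big)+\mathsf F(U),\qquad \mathsf F(0)=0 .
\]
Proposition \ref{P:symmetrizer} provides a symmetrizer, and it is not affected by the scalar factor $a^{-1}$. Let $\nabla^\alpha$ be a product of at most $N$ of the $\nabla_I$. The Moser product and commutator estimates give
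\begin{gather*}
\big(\partial_t-a^{-1}\sA^I(U)\nabla_I-\mathsf F'(0)\big)\nabla^\alpha U=\varrho_\alpha,\\
\|\varrho_\alpha\|_0\le C_N\big(a^{-1}+\|U\|_{C^1}\big)\|U\|_N+C_Na^{-1}.
\end{gather*}
The operator on the left does not depend on $\alpha$. By the equation, $\partial_tU$ is uniformly bounded. Hence (A) applies with a constant $C_1$ that is independent of $N$, $T$ and $a_0$.

Sum over $\alpha$, using $\sum_\alpha\|\nabla^\alpha U\|_0$ as the $H^N$ norm. Choose $\eta_N$ so small that $\sum_\alpha\|\varrho_\alpha\|_0\le\|U\|_N+C_Na^{-1}$. Gr\"onwall's inequality then gives the claim with $C_0=2C_1$.
\end{proof}

Decay comes from the homogeneous problem. Let $L_0=\mathsf G'(0)$ and $\mathbb V=\ker\mathsf D'(0)$.

\begin{lemma}\label{L:ode}
The space $\mathbb V$ is invariant under $L_0$. There is a $\gamma>H$ such that $|e^{tL_0}\Psi|\le Ce^{-\gamma t}|\Psi|$ for all $\Psi\in\mathbb V$ and $t\ge0$.
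\end{lemma}

\begin{proof}
For homogeneous fields, Lemma \ref{L:subsidiary} gives $|\mathsf D'(\Psi)\mathsf G(\Psi)|\le C|\mathsf D(\Psi)|$. Apply this to $\varepsilon\Psi$ with $\Psi\in\mathbb V$, and let $\varepsilon\to0$. We obtain $\mathsf D'(0)L_0\Psi=0$, which is the invariance.

A solution of $\dot\Psi=L_0\Psi$ in $\mathbb V$ is thus a homogeneous solution of all the equations $\eqref{E:struct}=0$ and $\eqref{E:alg}=0$, linearized at flat de Sitter space. In particular, its connection and curvature entries are the linearized connections and curvatures of its coframes. Let $u=\delta e-\delta f$. By Lemma \ref{L:manifold}(i), $u$ is symmetric and trace-free. The Ricci contraction of $eu$ is then $2u$, so the same lemma gives
\[
\delta(\Ric(g)-\Lambda g)=-\mu u,\qquad \delta(\Ric(\tilde g)-\Lambda\tilde g)=\kappa\mu u .
\]
Subtracting, we see that the metric perturbation $2u$ has $\delta(\Ric-\Lambda g)=-m^2u$. The contracted Bianchi identity then shows that $u$ is divergence-free. In the orthonormal frame of the background, this reads
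\[
\dot u_{00}+4Hu_{00}=0,\qquad \dot u_{0I}+4Hu_{0I}=0 .
\]
Also, $u_{II}=u_{00}$.

For a homogeneous metric with flat slices, unit lapse, zero shift and second fundamental form $k$, the spatial part of the Ricci endomorphism is $\dot k+(\tr k)k$. By rotation invariance, the trace-free part $w$ of $u_{IJ}$ decouples from the other components. It therefore satisfies
\[
\ddot w+3H\dot w+m^2w=0 .
\]
Since $m^2>2H^2$, both characteristic roots have real part less than $-H$. Thus $u$ and its time derivatives are $O(e^{-\gamma t})$ for some $\gamma\in(H,3H)$.

Next, the linearization of $\tilde\cT_s=0$ says that $\delta\tilde\omega^{IJ}=0$ and that $\delta k$ is symmetric. The equation for $\tilde g$ gives
\[
\delta\dot k_{IJ}+3H\delta k_{IJ}+H(\tr\delta k)\delta_{IJ}=\kappa\mu u_{IJ}.
\]
Hence $\delta k$ and its time derivatives are also $O(e^{-\gamma t})$. By the structure equations, all the entries of $\Psi$ are constant linear combinations of $u$, $\delta k$ and their time derivatives. Since $\mathbb V$ is finite dimensional, the lemma follows.
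\end{proof}

\begin{proposition}\label{P:low}
Let $i\ge2$ be an integer. Suppose that $U$ solves the reduced system on $[0,T]$, with $\sY=0$ and with $\|U(t)\|_i$ sufficiently small. Put
\[
\varrho_i(t)=\|\Psi(t)\|_i^2+a(t)^{-1}\big(1+\|U(t)\|_{i+1}\big).
\]
Then, with $C$ independent of $T$ and $a_0$,
\[
\|\Psi(t)\|_i\le Ce^{-\gamma t}\|\Psi(0)\|_i+C\varrho_i(t)+C\int_0^te^{-\gamma(t-t')}\varrho_i(t')\,dt' .
\]
\end{proposition}

\begin{proof}
Split $\Psi=\Psi^0+\Psi^1$, with $\Psi^0\in\mathbb V$ and $\Psi^1\in\mathbb V^\perp$. Then $\Psi^1$ is a linear function of $\mathsf D'(0)\Psi$. By \eqref{E:expanding} and $\sY=0$, we have $\mathsf D'(0)\Psi=O(\Psi^2)+\mathfrak e$. Since $H^i$ is an algebra, $\|\Psi^1\|_i\le C\varrho_i$.

Projecting the evolution equation onto $\mathbb V$ gives $\|\partial_t\Psi^0-L_0\Psi^0\|_i\le C\varrho_i$. The claim now follows from Duhamel's formula and Lemma \ref{L:ode}.
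\end{proof}

\section{Local existence and uniqueness}

We are now in a position to prove Theorem \ref{T:local}. The equations and the gauge are invariant under $t\mapsto-t$, $v_0\mapsto-v_0$, so it suffices to consider $t\ge0$.

\subsection{Solution of the reduced system}

The data satisfy $\sigma_eR=0$ and $Re=\cP_e$. The hypotheses therefore place $z$ within $C(\rho)\delta$ of a compact set of Einstein states that depends only on $\rho$ and the constants in \eqref{E:HR}. For small $\delta$, Proposition \ref{P:symmetrizer} and (B) give a unique solution $\Theta$ of \eqref{E:reduced}. It has the regularity and the continuous dependence stated in the theorem.

\subsection{Return to the field equations}\label{S:return}

Since $r>5/2$, the solution is of class $C^1$, and $\sY\in C^0([0,T],H^{r-1})$. By Lemma \ref{L:subsidiary}, $\sY$ solves a linear homogeneous system to which (A) applies. By Definition \ref{D:data}, $\sY(0)=0$. Hence $\sY=0$ for as long as the solution exists and $z$ stays near the Einstein states.

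Together with \eqref{E:red1}, this says that all the quantities \eqref{E:struct} and \eqref{E:alg} vanish. Thus $\omega$ and $\tilde\omega$ are the Levi-Civita connections of $e$ and $f$, their curvatures are $R$ and $\tilde R$, the coframes satisfy $e_a\wedge f^a=0$, and \eqref{E:tetrad} holds. The two metrics therefore solve \eqref{E:HR}.

Conversely, take any solution of \eqref{E:HR} in the stated class and gauge. As noted before Definition \ref{D:data}, all the quantities \eqref{E:struct} and \eqref{E:alg} vanish for it. It therefore solves \eqref{E:reduced} as long as $z$ stays near the Einstein states. Uniqueness follows from (B) and a continuity argument in $t$. This proves Theorem \ref{T:local}. \qed

\section{Global existence}

Throughout this section, $\Lambda=3H^2$ with $H>0$, and $m^2>2H^2$.

\subsection{Future stability}

\begin{proposition}\label{P:future}
Let $\Sigma$ be any closed oriented three-manifold with a smooth coframe $\vartheta$, and let $j\ge2$ be an integer. There are $N$, $\varepsilon_1>0$ and $C$ with the following property. Suppose that $0<\varepsilon\le\varepsilon_1$ and $a_0\ge1/\varepsilon$, and that an initial data set satisfies $\|U(0)\|_N\le\varepsilon$. Then the solution of \eqref{E:HR} exists for all $t\ge0$, and
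\[
\|F(t)-I\|_j+e^{Ht}\|\Psi(t)\|_j\le C\varepsilon .
\]
Moreover, $F(t)$ converges in $H^j$ as $t\to\infty$, and both metrics are future causally geodesically complete.
\end{proposition}

\begin{proof}
Choose $N\ge j+2$ so that $C_0/(N-j-1)\le H/2$. This is possible because $C_0$ does not depend on $N$. Consider an interval $[0,T]$ on which the solution exists and satisfies
\begin{equation}\label{E:boot}
\|F(t)-I\|_{j+1}+e^{Ht/2}\|\Psi(t)\|_{j+1}\le\varepsilon^{3/4}.
\end{equation}
On this interval $\sY=0$, by Section \ref{S:return}.

Since $H^{j+1}\subset C^1$, Proposition \ref{P:high} applies when $\varepsilon$ is small, and gives $\|U(t)\|_N\le C\varepsilon e^{C_0t}$. Interpolating with \eqref{E:boot}, we obtain
\[
\|U(t)\|_{j+2}\le Ce^{C_0t/(N-j-1)}\le Ce^{Ht/2}.
\]
Since $a^{-1}\le\varepsilon e^{-Ht}$, it follows that $\varrho_{j+1}\le C\varepsilon e^{-Ht/2}$. Proposition \ref{P:low} now gives $\|\Psi(t)\|_{j+1}\le C\varepsilon e^{-Ht/2}$. Integrating $\partial_tF=(k-H)F$, we also get $\|F(t)-I\|_{j+1}\le C\varepsilon$.

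For small $\varepsilon$, these bounds strictly improve \eqref{E:boot}. By the continuation criterion in (B), the solution exists and satisfies them for all $t\ge0$. They imply that $\varrho_j\le C\varepsilon e^{-Ht}$. Since $\gamma>H$, a second application of Proposition \ref{P:low} gives $\|\Psi(t)\|_j\le C\varepsilon e^{-Ht}$. In particular, $\partial_tF$ is integrable in $H^j$, so $F$ converges.

Finally, consider a future directed causal geodesic of $g$ with affine parameter $s$. Let $P^a$ be the components of its velocity in the coframe $e^a$. Then $dt/ds$ is comparable to $P^0$, and
\[
\frac{dP^0}{ds}=-H\sum_I(P^I)^2+O(|\Psi|)(P^0)^2 .
\]
Hence $\frac{d}{dt}\log P^0\le C\varepsilon e^{-Ht}$, and $P^0$ is bounded above. Since $\Sigma$ is compact, the geodesic stays in a compact subset of the tangent bundle on every bounded interval of $s$. It is therefore future complete. The same argument applies to $\tilde g$.
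\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dS}]
Let $\vartheta$ be an orthonormal coframe of the unit sphere. De Sitter space satisfies \eqref{E:gauge}, with $f^I=H^{-1}\cosh(Ht)\vartheta^I$, and its state $z$ is the same Einstein state at every point.

Given $\varepsilon\le\varepsilon_1$, take $t_1$ large as the new origin of time, and let $a_0=H^{-1}\cosh(Ht_1)$. For de Sitter space at time $t_1$ we have $F=I$, $k=H\tanh(Ht_1)$ and $\tilde\omega^{IJ}=O(a_0^{-1})$. For large $t_1$, therefore, $a_0\ge1/\varepsilon$ and $\|U(t_1)\|_N\le\varepsilon/2$.

By (B) and Section \ref{S:return}, if $\varepsilon_0$ is small enough, the perturbed solution exists on $[0,t_1]$ and stays as close to de Sitter space in $H^N$ as we wish. In particular, $\|U(t_1)\|_N\le\varepsilon$. Proposition \ref{P:future} then gives existence for $t\ge t_1$, future completeness, and \eqref{E:nohair}. The rescaled metrics have a common limit because $F$ converges and $e-f$ tends to zero. The last assertion of the theorem follows because $\varepsilon$ was arbitrary. Reversing time completes the proof.
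\end{proof}

\subsection{Initial data}

We conclude by showing that the constraints have many solutions near the de Sitter data, with the two conformal classes prescribed independently.

\begin{proposition}\label{P:data}
Let $N\ge3$, and let $\gamma_0$ be the round metric of radius $1/H$ on $\mathbb S^3$. Let $\gamma_1,\gamma_2$ be metrics that are invariant under the antipodal map and sufficiently close to $\gamma_0$ in $H^{N+2}$. Then there is an initial data set of class $H^N$ whose two spatial metrics are conformal to $\gamma_1$ and $\gamma_2$. It tends to the de Sitter data in $H^N$ as $\gamma_1,\gamma_2\to\gamma_0$ in $H^{N+2}$.
\end{proposition}

\begin{proof}
We look for $g_s=e^{2\phi}\gamma_1$ and $\tilde g_s=e^{2\tilde\phi}\gamma_2$ such that, with $E_s=\sqrt{g_s^{-1}\tilde g_s}$,
\begin{equation}\label{E:Ham}
\tfrac12\Scal(g_s)=\sum_{n=0}^3\beta_ns_n(E_s),\qquad
\tfrac12\Scal(\tilde g_s)=\kappa\sum_{n=0}^3\beta_{4-n}s_n(E_s^{-1}).
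\end{equation}
By \eqref{E:Lambda}, these equations hold when $g_s=\tilde g_s=\gamma_0$. Their linearization there, in $(\phi,\tilde\phi)$, is
\[
\big({-2}(\Delta+3H^2)\phi+3\mu(\phi-\tilde\phi),\ -2(\Delta+3H^2)\tilde\phi-3\kappa\mu(\phi-\tilde\phi)\big).
\]
On $\phi-\tilde\phi$ it acts as $-2\Delta+3(m^2-2H^2)$, which is invertible. On $\kappa\phi+\tilde\phi$ it acts as $-2(\Delta+3H^2)$. The kernel of this operator consists of the first spherical harmonics, which are odd, so it is invertible on even functions. The implicit function theorem gives even solutions $\phi,\tilde\phi\in H^{N+2}$ of \eqref{E:Ham}.

Choose orthonormal coframes $e_s$ and $f_s$ for the two metrics, close to $H^{-1}\vartheta$, with no $v_0$ component and with $\Phi_s=0$. Let $\omega_s,\tilde\omega_s$ be their three-dimensional Levi-Civita connections, and let $R_s,\tilde R_s$ be the curvatures of these connections. Then the spatial parts of \eqref{E:struct} vanish, and so do $\cH_s$ and $\tilde\cH_s$.

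The identity for $d\Phi$ gives $\cK_s=0$. The form $\cV_s\in\Omega^{3,4}$ vanishes because none of its factors contains $v_0$. The equations $\cG_s=0$ and $\tilde\cG_s=0$ are exactly \eqref{E:Ham}. Hence $c_s=0$, whatever the time parts are. By Lemma \ref{L:manifold}(ii), we can solve $c_t=0$ pointwise for $z_t$ as a smooth function of the spatial parts. This completes the initial data set.
\end{proof}

\end{document}
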